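\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Maximal subgroups of $\SL(n)$ which meet\\ every conjugacy class}
\author{Claude}
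\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Jordan observed in the nineteenth century that a proper subgroup of a finite group misses some conjugacy class. A group with this property is called \emph{invariably generated}. Free groups do not have it \cite{Wi76}, and Kantor, Lubotzky and Shalev \cite{KLS15} asked what happens for arithmetic groups, and first of all for $\SL(n,\Z)$. For a finitely generated group this is a question about the maximal subgroups of infinite index whose existence was discovered by Margulis and Soifer \cite{MS81}: can one of them contain a conjugate of every element?

It is not even clear that each single element lies in such a subgroup. Call $g\in\SL(n,\Z)$ \emph{complex} if every positive power of $g$ has a non-real eigenvalue, and call a subgroup \emph{thin} if it is Zariski-dense and of infinite index. Gelander and Meiri \cite{GM16} asked whether a thin subgroup of $\SL(3,\Z)$ can contain a complex element. They pointed out that this would give a thin group whose limit set is the whole projective space. We consider both sides of their question:
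\begin{itemize}
\item Which conjugacy classes can a maximal subgroup of infinite index meet?
\item Can a finitely generated thin group act minimally on projective space?
\end{itemize}

Our main result is that the first question has the strongest possible answer once $\Z$ is replaced by $\Z[i]$ or $\F_q[t]$.

\begin{thm}\label{thm rings}
Let $n\ge 3$, and let $\OO$ be the ring of integers of an imaginary quadratic field or the ring $\F_q[t]$. Then $\SL(n,\OO)$ has a maximal subgroup of infinite index which meets every conjugacy class. In particular, $\SL(n,\OO)$ is not invariably generated, and each of its elements lies in a thin subgroup.
\end{thm}

Equivalently, $\SL(n,\OO)$ has an infinite primitive permutation action in which every element has a fixed point. Theorem \ref{thm rings} is a special case of a result which covers all lattices of type $A$, in every characteristic, apart from two families.

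\begin{thm}\label{thm lattices}
Let $G$ be the group of rational points of a simply connected, absolutely almost simple, isotropic group of type $A$ over a local field. Assume that $G$ is not $\SL(n,\R)$ or $\SL(n,\Q_p)$ with $n\ge3$. Then no lattice $\Gamma\le G$ is invariably generated.

More precisely, $\Gamma$ has a subgroup $H$ of infinite index which meets every conjugacy class of $\Gamma$ and is, modulo the center of $G$, a free product of cyclic groups. If $\Gamma$ is finitely generated, then $H$ is contained in a maximal subgroup of infinite index.
\end{thm}

Among real Lie groups this includes $\SL(n,\C)$, $\SL(n,\HH)$ and $\SU(p,q)$. For $\SL(n,\Z)$ we show that the complex elements are the only possible obstruction.

\begin{thm}\label{thm real}
Let $n\ge3$. There is a maximal subgroup of infinite index in $\SL(n,\Z)$ which contains a conjugate of every element that is not complex.
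\end{thm}

Finally, we answer the second question in dimension four.

\begin{thm}\label{thm minimal}
The group $\SL(4,\Z)$ has a finitely presented thin subgroup which contains a complex element and acts minimally on $\PP^3(\R)$. This subgroup is virtually the fundamental group of a closed hyperbolic $3$-manifold.
\end{thm}

\begin{rem}
Gelander \cite{Ge15} proved that non-elementary convergence groups are not invariably generated, which settles the case of rank one. Gelander and Meiri \cite{GM17} found the first such examples among arithmetic groups with the congruence subgroup property. The plan of conjugating a representative of each class into ping-pong position comes from these papers and from \cite{Wi76}, and our sequence of ping-pong neighborhoods is the one used to count maximal subgroups in \cite{GM16}. The new point is Proposition \ref{prop tame}. It implies that over any local division ring other than $\R$ and $\Q_p$, every element of a lattice has a conjugate which moves points like a high power of a rank one unipotent, whatever its eigenvalues are.
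\end{rem}

\begin{rem}
Dey and Hurtado \cite{DH24} constructed infinitely generated thin groups which act minimally on the full flag variety. We know of no finitely generated thin subgroup of $\SL(n,\Z)$, $n\ge3$, prior to Theorem \ref{thm minimal}, which acts minimally on projective space. Thin $3$-manifold groups in $\SL(4,\Z)$ are known from convex projective geometry \cite{ADLM25,Le26}, but a group which preserves a properly convex domain does not act minimally. Our example is a reflection group in $\mathrm{O}(3,3)$, and its dynamics is controlled by a theorem of Danciger, Gu\'eritaud, Kassel, Lee and Marquis, Theorem \ref{thm DGKLM}.
\end{rem}

\begin{rem}
We do not settle the two original questions over $\Z$. It remains open whether $\SL(n,\Z)$ is invariably generated, and whether a thin subgroup of $\SL(3,\Z)$ can contain a complex element. Section \ref{sec questions} explains where the method stops.
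\end{rem}

\section{Preliminaries}

\subsection{The groups}

Let $F$ be a local field and let $n\ge2$. In Sections 2--4 the letter $G$ denotes one of the following groups.
\begin{itemize}
\item[(I)] $G=\SL(n,D)$, where $D$ is a finite-dimensional central division algebra over $F$.
\item[(II)] $G=\SU(h)$, where $D$ is a separable quadratic extension of $F$, and $h$ is a non-degenerate isotropic Hermitian form on $D^n$, linear in the second variable.
\end{itemize}
These are all the simply connected, absolutely almost simple, isotropic groups of type $A$ over $F$, see \cite{Ti66}. The groups $\SL(2,\R)$ and $\SL(2,\Q_p)$ also occur in (II). Hence every group in Theorem \ref{thm lattices} can be written in one of these forms with $D\neq\R,\Q_p$.

We regard $V:=D^n$ as a right vector space, with basis $e_1,\dots,e_n$ and dual basis $e_1^*,\dots,e_n^*$. The norm $\|\cdot\|$ of a vector or a matrix is the largest absolute value of an entry. A matrix is \emph{scalar} if it equals $dI$ with $d$ central in $D$. The center of $G$ consists of its scalar matrices.

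In case (II) we choose the basis so that $e_1$ and $e_n$ are isotropic and orthogonal to the other basis vectors, and $h(e_1,e_n)$ is a non-zero element of trace zero. In both cases $G$ then contains $\SL(2,F)$, acting on $e_1,e_n$ and fixing the other basis vectors. We fix $t\in F$ with $|t|>1$ and put
$$a:=\diag(t,1,\dots,1,t^{-1})\in G .$$

The Howe--Moore theorem \cite{HM79} says that the action of $G$ on $G/\Gamma$ is mixing for every lattice $\Gamma$. Applied to the sets $U_2\Gamma$ and $U_1^{-1}\Gamma$, it gives:

\begin{thm}[Howe--Moore]\label{thm HM}
Let $\Gamma\le G$ be a lattice, let $U_1,U_2\subseteq G$ be non-empty open sets, and let $b\in G$ be such that $b^j\to\infty$. Then $\Gamma\cap U_1b^jU_2\neq\emptyset$ for all large $j$.
\end{thm}

\subsection{Projective space}

Let $\PP$ be the space of lines $vD$ in $V$, with a compatible metric. For $A\subseteq\PP$ we write $(A)_\e$ for the open $\e$-neighborhood of $A$. Put $p_*:=e_1D$, and let $L_*\subseteq\PP$ be the hyperplane defined by $e_n^*=0$.

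A \emph{flag} is a pair $(v,f)$ consisting of a non-zero vector and a non-zero linear functional such that $f(v)=0$. In case (II) we also require $f=h(v,\cdot)$. Up to scaling, $G$ is transitive on flags; in case (II) this is Witt's theorem. So for every flag there are $x\in G$ and $d,d'\in D^\times$ such that
\begin{equation}\label{eq corner}
(x^{-1}Tx)_{1n}=d\,f(Tv)\,d'\qquad\text{for every matrix }T .
\end{equation}
Conversely, every $x\in G$ satisfies \eqref{eq corner} for some flag.

\begin{lemma}\label{lem generic}
If $T$ is a non-scalar matrix, then $\{x\in G\mid (x^{-1}Tx)_{1n}\neq0\}$ is open and dense in $G$.
\end{lemma}

\begin{proof}
The map $x\mapsto(x^{-1}Tx)_{1n}$ is a regular function, with values in $D$, on a connected algebraic group. If it is not the zero function, then it does not vanish on any non-empty open subset of $G$.

Since $T$ is not scalar and $n\ge2$, there is a vector $v$ with $Tv\notin vD$. So there is a functional $f$ with $f(v)=0$ and $f(Tv)\neq0$. In case (I), \eqref{eq corner} shows that our function is non-zero. In case (II) the algebraic group becomes $\SL(n)$ over $D$, and the same argument applies after this extension of scalars.
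\end{proof}

\subsection{Tame elements}

\begin{defin}
An element $g\in G$ is \emph{tame} if there are $x\in G$ and $c>0$ such that
\begin{equation}\label{eq tame}
|(x^{-1}g^mx)_{1n}|\ge c\,\|g^m\|
\end{equation}
for every $m\in\Z$ for which $g^m$ is not scalar.
\end{defin}

The linear map $T\mapsto x^{-1}Tx$ depends continuously on $x$. Hence, if \eqref{eq tame} holds for some set of exponents, then it holds for the same exponents on a whole neighborhood of $x$, with $c/2$ in place of $c$.

\begin{lemma}[A criterion for tameness]\label{lem criterion}
Elements of finite order are tame. An element $g$ is also tame if some flag $(v,f)$ satisfies
\begin{equation}\label{eq liminf}
\liminf_{|m|\to\infty}\frac{|f(g^mv)|}{\|g^m\|}>0 .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{lem generic}. If \eqref{eq liminf} holds, then by \eqref{eq corner} there are $m_0$, $c>0$ and a non-empty open set $U\subseteq G$ such that \eqref{eq tame} holds for $x\in U$ and $|m|\ge m_0$. By Lemma \ref{lem generic} we can choose $x\in U$ so that $(x^{-1}g^mx)_{1n}\neq0$ for the finitely many non-scalar $g^m$ with $|m|<m_0$. It remains to decrease $c$.
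\end{proof}

\begin{lemma}[Dynamics of tame elements]\label{lem dynamics}
Let $\Gamma\le G$ be a lattice and let $g\in\Gamma$ be tame. Let $y\in G$ and $\e>0$, and put $p:=yp_*$ and $L:=yL_*$. Then there is $\gamma\in\Gamma$ such that every non-scalar power of $\gamma g\gamma^{-1}$ maps $\PP\setminus(L)_\e$ into $(p)_\e$.
\end{lemma}

\begin{proof}
Choose an open neighborhood $U_1$ of $y$ and $\delta>0$ such that
$$y'(p_*)_\delta\subseteq(p)_\e\quad\text{and}\quad y'(L_*)_\delta\subseteq(L)_\e\qquad\text{for all }y'\in U_1.$$
Since $g$ is tame, there are a non-empty open set $U_2\subseteq G$ and $c>0$ such that $|T_{1n}|\ge c\|T\|$ whenever $T=ug^mu^{-1}$ with $u\in U_2$ and $g^m$ non-scalar.

For such $T$ and $j\ge1$, put $S:=a^jTa^{-j}$. Then $S_{1n}=t^{2j}T_{1n}$, while every other entry of $S$ has absolute value at most
$$|t|^j\|T\|\le c^{-1}|t|^{-j}|S_{1n}|.$$
On the vectors $v$ which represent points of $\PP\setminus(L_*)_\delta$, the ratio $|e_n^*(v)|/\|v\|$ is bounded away from zero. So there is $j_0$, independent of $T$, such that $S$ maps $\PP\setminus(L_*)_\delta$ into $(p_*)_\delta$ for $j\ge j_0$.

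By Theorem \ref{thm HM} there is an element $\gamma=y'a^ju\in\Gamma$ with $y'\in U_1$, $u\in U_2$ and $j\ge j_0$. Then $\gamma g^m\gamma^{-1}=y'Sy'^{-1}$ maps $\PP\setminus(L)_\e$ into $(p)_\e$.
\end{proof}

\subsection{Schottky systems}

\begin{lemma}\label{lem slots}
There are elements $y_i\in G$ and numbers $\e_i>0$, for $i\ge1$, such that $p_i:=y_ip_*$ and $L_i:=y_iL_*$ satisfy $(p_i)_{\e_i}\cap(L_j)_{\e_j}=\emptyset$ for all $i\neq j$.
\end{lemma}

\begin{proof}
For $s\in F$ let $y(s)\in\SL(2,F)\le G$ be the elementary matrix with $s$ in position $(n,1)$. Then $y(s)p_*\in y(s')L_*$ only if $s=s'$. Choose distinct non-zero $s_i\in F$ tending to $0$, and put $y_i:=y(s_i)$ and $d_{ij}:=\dist(p_i,L_j)$. For fixed $i$, the numbers $d_{ij}$ and $d_{ji}$ with $j\neq i$ are positive, and they have positive limits as $j\to\infty$. Hence
$$\e_i:=\tfrac13\inf_{j\neq i}\min(d_{ij},d_{ji})$$
is positive, and $d_{ij}>\e_i+\e_j$ for $i\neq j$.
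\end{proof}

\begin{prop}\label{prop schottky}
Let $\Gamma\le G$ be a lattice and let $Z$ be the group of scalar matrices in $\Gamma$. Let $\mathcal T\subseteq\Gamma$ be a set of tame elements which is not contained in $Z$. Then there is a subgroup $H$ of infinite index in $\Gamma$ such that $H$ contains $Z$ and a $\Gamma$-conjugate of every element of $\mathcal T$, and $H/Z$ is a free product of cyclic groups.
\end{prop}

\begin{proof}
Let $g_1,g_2,\dots$ be a sequence in $\mathcal T\setminus Z$ whose terms of even index exhaust $\mathcal T\setminus Z$. Take $p_i,L_i,\e_i$ from Lemma \ref{lem slots}. By Lemma \ref{lem dynamics} there is $\gamma_i\in\Gamma$ such that every non-trivial element of the cyclic group $C_i:=\langle\gamma_ig_i\gamma_i^{-1}\rangle Z/Z$ maps $\PP\setminus(L_i)_{\e_i}$ into $(p_i)_{\e_i}$.

Consider a product $w=c_1\cdots c_k$ with $k\ge1$, $1\neq c_l\in C_{i_l}$ and $i_l\neq i_{l+1}$. Choose an index $i$ different from $i_1,\dots,i_k$. Applying the letters from right to left, we get $wp_i\in(p_{i_1})_{\e_{i_1}}$. This set is disjoint from $L_i$, which contains $p_i$. So $w\neq1$, and the groups $C_i$ generate their free product in $\Gamma/Z$.

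Let $H$ be the preimage in $\Gamma$ of the group generated by the $C_i$ with $i$ even. The $C_i$ with $i$ odd generate an infinite group which meets $H/Z$ trivially. Hence $H$ has infinite index.
\end{proof}

\section{Proof of Theorems \ref{thm rings} and \ref{thm lattices}}

Both theorems will follow from Proposition \ref{prop schottky} and the next statement.

\begin{prop}\label{prop tame}
Assume that $D$ is neither $\R$ nor $\Q_p$. Then every element of $G$ which generates a discrete subgroup is tame.
\end{prop}

By Lemma \ref{lem criterion} we may assume that $g$ has infinite order, so that $\|g^m\|\to\infty$ as $|m|\to\infty$, and we have to find a flag satisfying \eqref{eq liminf}.

Let us first describe the idea. If several eigenvalues of $g$ have maximal absolute value, then $g^mv$ need not converge in $\PP$. It accumulates on an orbit of a compact abelian group, and the hyperplane $f=0$ has to avoid this orbit. Over $\C$ the orbit may be a torus of large dimension, but we can choose the flag so that only one of the dominant eigenvalues contributes to $f(g^mv)$. Over a non-archimedean field the eigenvalues need not lie in $D$, and we cannot separate them in this way. There we use instead that the orbit is parametrized by finitely many copies of $\Z_p$, which is too small to meet a typical hyperplane.

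We write $\asymp$ for equality up to positive multiplicative constants independent of $m$. In case (II) the adjoint of $g^m$ is $g^{-m}$, so
\begin{equation}\label{eq symmetric}
|h(v,g^{-m}v)|=|h(v,g^mv)|\quad\text{and}\quad\|g^{-m}\|\asymp\|g^m\|.
\end{equation}
In that case it is therefore enough to consider $m\to+\infty$.

\begin{claim}\label{claim arch I}
In case (I) with $D=\C$ or $D=\HH$, some flag satisfies \eqref{eq liminf}.
\end{claim}

\begin{proof}
The assertion is invariant under conjugation in $\GL(n,D)$. Every quaternionic matrix is conjugate to a complex matrix in Jordan form \cite{Wie55}. So we may assume that $g$ is a complex Jordan matrix with $|\det g|=1$, and we will take $v$ and $f$ with complex entries. Let $R$ and $r$ be the largest and the smallest absolute value of an eigenvalue. Recall that if $J$ is a Jordan block of size $d+1$ with eigenvalue $\lambda$, then for every $m\in\Z$ the upper right entry of $J^m$ is $\binom md\lambda^{m-d}$ and the diagonal entries are $\lambda^m$.

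Suppose that $R=1$. Then $r=1$. Since $g$ is unbounded, a largest block $J$ has size $d+1\ge2$, and $\|g^m\|\asymp|m|^d$ for $m\neq0$. Let $v$ be the last basis vector of $J$ and let $f$ be its first coordinate. Then $f(v)=0$ and $|f(g^mv)|=|\binom md|$, which gives \eqref{eq liminf}.

Suppose that $R>1$, so that $r<1$. Let $J_+$ be a largest block among those with eigenvalue of absolute value $R$, and let $J_-$ be a largest block among those with eigenvalue of absolute value $r$. Denote their sizes by $d_\pm+1$. For $m\ge1$ we have
$$\|g^m\|\asymp m^{d_+}R^m\quad\text{and}\quad\|g^{-m}\|\asymp m^{d_-}r^{-m}.$$
Let $v_\pm$ be the last basis vector of $J_\pm$. Let $f_\pm$ be the sum of the first and the last coordinates of this block, or its only coordinate if $d_\pm=0$. Put $v:=v_++v_-$ and $f:=f_+-f_-$. Then $f(v)=1-1=0$ and
$$f(g^mv)=f_+(J_+^mv_+)-f_-(J_-^mv_-).$$
As $m\to+\infty$, the first term has absolute value $\asymp m^{d_+}R^m$ and the second tends to zero. As $m\to-\infty$, the second term has absolute value $\asymp|m|^{d_-}r^{m}$ and the first tends to zero.
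\end{proof}

\begin{claim}\label{claim arch II}
In case (II) with $D=\C$, some flag satisfies \eqref{eq liminf}.
\end{claim}

\begin{proof}
Let $V_\lambda$ denote the generalized eigenspaces of $g$. The form $h$ pairs $V_\lambda$ perfectly with $V_{1/\bar\lambda}$, and $V_\lambda$ is orthogonal to all the other generalized eigenspaces. Let $R$ be the spectral radius. Among the eigenvalues of absolute value $R$, choose $\lambda$ with a Jordan block of the largest size $d+1$. Put $N:=(g-\lambda)|_{V_\lambda}$. For $m\to+\infty$ we have $\|g^m\|\asymp m^dR^m$ and
\begin{equation}\label{eq jordan}
g^mu=\tbinom md\lambda^{m-d}N^du+o(m^dR^m)\qquad(u\in V_\lambda).
\end{equation}

Suppose that $R>1$. Then $V_\lambda$ and $V_{1/\bar\lambda}$ are totally isotropic. Choose $u\in V_\lambda$ and $w\in V_{1/\bar\lambda}$ with $h(w,N^du)\neq0$. After multiplying $w$ by a complex number of absolute value one, we may assume that $h(w,u)$ has real part zero. Then $v:=u+w$ is isotropic, and
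$$h(v,g^mv)=h(w,g^mu)+h(u,g^mw).$$
By \eqref{eq jordan} the first term has absolute value $\asymp m^dR^m$ for large $m$, and the second tends to zero.

Suppose that $R=1$. Then $d\ge1$, since $g$ is unbounded. The restriction of $h$ to $V_\lambda$ is non-degenerate, and it is indefinite because $g$ is unbounded on $V_\lambda$. The operator $N^d$ is non-zero and nilpotent, so it is not scalar. Lemma \ref{lem generic}, applied to $\SU(h|_{V_\lambda})$, gives an isotropic $v\in V_\lambda$ with $h(v,N^dv)\neq0$. By \eqref{eq jordan}, $|h(v,g^mv)|\asymp m^d$ for large $m$.

In both cases we conclude by \eqref{eq symmetric}.
\end{proof}

Assume from now on that $F$ is non-archimedean, with residue characteristic $p$. Regard $g$ as an $F$-linear operator on $V$, and let $R$ be the largest absolute value of its eigenvalues in an algebraic closure of $F$. If $R\le1$, then the characteristic polynomial of $g$ has integral coefficients and the positive powers of $g$ are bounded. Hence $R>1$.

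Since $F$ is complete, the characteristic polynomial factors over $F$ according to the absolute values of its roots. This gives a $g$-invariant decomposition $V=V^+\oplus V'$, where $V^+$ corresponds to the roots of absolute value $R$. The projection $\pi$ onto $V^+$ is a polynomial in $g$ over $F$, so $V^+$ and $V'$ are $D$-subspaces. The determinant of $g$ over $F$ has absolute value one, so $V^+\neq V$.

Choose $N\ge1$ and $c\in F$ with $|c|=R^N$, and put $k:=c^{-1}g^N|_{V^+}$. All the eigenvalues of $k$ have absolute value one, so $k$ generates a relatively compact group. After replacing $N$ and $c$ by $lN$ and $c^l$ for a suitable $l$, we may assume that the operator norm $\eta:=\|k-1\|$ is less than $1$, and that $\eta\le|p|$ if $F$ has characteristic zero. The binomial formula then gives
\begin{equation}\label{eq rj}
\|k^{p^j}-1\|\le r_j:=
\begin{cases}
|p|^j&\text{in characteristic }0,\\
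\eta^{p^j}&\text{in characteristic }p.
\end{cases}
\end{equation}

For $v\in V$ with $\pi v\neq0$, let $Y(v)$ be the closure of
$$\{g^ik^l\pi v\mid 0\le i<N,\ l\ge0\}.$$
It is a compact subset of $V^+\setminus\{0\}$. Write $m=Nl+i$ with $0\le i<N$. As $m\to+\infty$ we have $\|g^m\|\asymp|c|^l$ and $c^{-l}g^mv-g^ik^l\pi v\to0$. Therefore:
\begin{equation}\label{eq Y}
\text{if $f$ has no zero on $Y(v)$, then }\ \liminf_{m\to+\infty}\frac{|f(g^mv)|}{\|g^m\|}>0 .
\end{equation}

\begin{claim}\label{claim null}
Assume that $D\neq\Q_p$. Let $W$ be a finite-dimensional right $D$-vector space, and let $\psi\colon V^+\to W$ be an injective linear map. Then almost every $f\in W^*$, with respect to Haar measure, has no zero on $\psi(Y(v))$.
\end{claim}

\begin{proof}
Let $s>0$ be such that multiplication by $d\in D^\times$ scales the Haar measure of $D$ by $|d|^s$. A ball of radius $r$ in $D$ has measure $O(r^s)$. We have
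\begin{equation}\label{eq small}
p^jr_j^s\to0 .
\end{equation}
In characteristic $p$ this is clear from \eqref{eq rj}. In characteristic zero it holds because $|p|^s=p^{-[D:\Q_p]}\le p^{-2}$.

Fix a basis of $W$. By \eqref{eq rj}, the set $Y:=\psi(Y(v))$ is covered by $Np^j$ balls of radius $O(r_j)$ whose centers lie in $Y$. By scaling, it is enough to consider the functionals $f$ in the unit ball of $W^*$. If such an $f$ vanishes somewhere on the ball with center $y$, then $|f(y)|=O(r_j)$.

The norms of the points of $Y$ are bounded away from zero. So $y$ has a coordinate whose absolute value is bounded below, uniformly in $y$. Once the other coordinates of $f$ are fixed, the condition $|f(y)|=O(r_j)$ confines the corresponding coordinate of $f$ to a ball of radius $O(r_j)$. By Fubini's theorem, the set of $f$ in the unit ball which have a zero on $Y$ has measure $O(p^jr_j^s)$ for every $j$. It is null by \eqref{eq small}.
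\end{proof}

\begin{claim}\label{claim nonarch}
If $D$ is non-archimedean and $D\neq\Q_p$, then some flag satisfies \eqref{eq liminf}.
\end{claim}

\begin{proof}
Let $V^-$ and $\pi^-$ be the subspace and the projection obtained by applying the above construction to $g^{-1}$.

In case (I), choose $v$ outside the four proper subspaces $V^+$, $V^-$, $\ker\pi$ and $\ker\pi^-$. Both $V^+$ and $V^-$ inject into $W:=V/vD$. By Claim \ref{claim null} and \eqref{eq Y}, applied to $g$ and to $g^{-1}$, almost every $f\in W^*$ gives a flag $(v,f)$ which satisfies \eqref{eq liminf}.

Consider case (II). The subspace $V^+$ is totally isotropic, because $h$ is $g$-invariant and $g^{-m}$ tends to zero on $V^+$ as $m\to+\infty$. The same holds for $V^-$. Since $g^{-1}$ is the adjoint of $g$, the projection $\pi^-$ is the adjoint of $\pi$. Hence every functional on $V^+$ has the form $h(w,\cdot)$ with $w\in V^-$.

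Fix $0\neq u\in V^+$. By Claim \ref{claim null} there is $w\in V^-$ such that $h(w,\cdot)$ has no zero on $Y(u)$. After multiplying $w$ by an element of $D^\times$, we may assume that $h(w,u)$ has trace zero over $F$. Then $v:=u+w$ is isotropic. We have $\pi v=u$, so $Y(v)=Y(u)$, and $h(v,\cdot)$ agrees with $h(w,\cdot)$ on $V^+$. Now \eqref{eq Y} and \eqref{eq symmetric} give \eqref{eq liminf}.
\end{proof}

Claims \ref{claim arch I}, \ref{claim arch II} and \ref{claim nonarch} prove Proposition \ref{prop tame}.

\begin{proof}[Proof of Theorem \ref{thm lattices}]
Every element of $\Gamma$ is tame by Proposition \ref{prop tame}. Proposition \ref{prop schottky}, with $\mathcal T=\Gamma$, gives the subgroup $H$.

Assume that $\Gamma$ is finitely generated. Then the union of a chain of proper subgroups is proper, so by Zorn's lemma $H$ lies in a maximal subgroup $M$. The image of $M$ in any finite quotient of $\Gamma$ meets every conjugacy class, so by Jordan's theorem it is the whole quotient. Thus $M$ is proper and profinitely dense, and therefore has infinite index.
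\end{proof}

\begin{proof}[Proof of Theorem \ref{thm rings}]
The group $\SL(n,\OO)$ is a finitely generated lattice in $\SL(n,\C)$ or in $\SL(n,\F_q((1/t)))$, so Theorem \ref{thm lattices} gives a maximal subgroup $M$ as required. Every element lies in a conjugate of $M$. Finally, $M$ is Zariski-dense. Indeed, a polynomial over $\OO$ which vanishes on $M$ vanishes on $\SL(n,\OO)$ modulo every non-zero ideal, by profinite density, and hence vanishes on $\SL(n,\OO)$.
\end{proof}

\section{Proof of Theorem \ref{thm real}}

In this section $G=\SL(n,\R)$ and $\Gamma=\SL(n,\Z)$. Let $\mathcal T$ be the set of elements of $\Gamma$ which are not complex.

\begin{claim}\label{claim real tame}
Every $g\in\mathcal T$ is tame.
\end{claim}

\begin{proof}
We may assume that $g$ has infinite order. Choose $N\ge1$ such that all the eigenvalues of $g^N$ are positive. The Jordan form shows that $g^{Nl}/\|g^{Nl}\|$ converges as $l\to+\infty$, and also as $l\to-\infty$. So the matrices $g^m/\|g^m\|$ have only finitely many limit points $T_1,\dots,T_k$ as $|m|\to\infty$. Each $T_i$ has norm one and determinant zero, so it is not scalar. By Lemma \ref{lem generic} and \eqref{eq corner}, there is a flag with $f(T_iv)\neq0$ for all $i$. This flag satisfies \eqref{eq liminf}.
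\end{proof}

\begin{claim}\label{claim cosets}
The set $\mathcal T$ meets every coset $\gamma\Lambda$ of every finite index subgroup $\Lambda\le\Gamma$.
\end{claim}

\begin{proof}
Let $b\in G$ be diagonal with distinct positive entries. In every exterior power, $b^j$ converges after normalization to a projection of rank one. So if $U$ is a small neighborhood of the identity and $j$ is large, then every element of $Ub^jU$ has a simple eigenvalue of maximal absolute value in every exterior power. The eigenvalues of such an element have distinct absolute values, so they are real. By Theorem \ref{thm HM}, the lattice $\Lambda$ meets $\gamma^{-1}Ub^jU$ for large $j$.
\end{proof}

By Claim \ref{claim real tame} and Proposition \ref{prop schottky}, there is a subgroup $H$ of infinite index which contains a conjugate of every element of $\mathcal T$. By Claim \ref{claim cosets}, the image of $H$ in any finite quotient of $\Gamma$ meets every conjugacy class. So $H$ is profinitely dense, by Jordan's theorem. Any maximal subgroup of $\Gamma$ which contains $H$ has infinite index, and Theorem \ref{thm real} follows.

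\section{Proof of Theorem \ref{thm minimal}}

In this section $\PP=\PP^3(\R)$. The idea is to construct a group which preserves a fibration of $\PP$ by projective lines, acts minimally on the base, and contains an element which rotates one of the fibers by an irrational angle. The lines of $\PP$ form the Klein quadric, so we look for a subgroup of $\mathrm O(3,3)$ whose limit set in this quadric is a $2$-sphere. The relation between such spheres and fibrations goes back to Gluck and Warner \cite{GlW83}.

Let $r_1,\dots,r_6$ be the standard basis of $\Z^6$, with indices modulo $6$. Define a symmetric bilinear form by $(r_i,r_i)=2$ and
\begin{gather*}
(r_1,r_2)=-3,\qquad(r_3,r_4)=-6,\qquad(r_5,r_6)=-3,\\
(r_2,r_3)=(r_4,r_5)=(r_6,r_1)=-1,
\end{gather*}
all the other products being zero. Put $q(x):=(x,x)$. Expanding both sides, one checks that
\begin{equation}\label{eq split}
\begin{split}
2q(x)={}&(2x_1-3x_2-x_6)^2+(2x_3-x_2-6x_4)^2+(2x_5-x_4-3x_6)^2\\
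&-(2x_2+5x_4+x_6)^2-(-x_2+2x_4+x_6)^2-(-x_2+2x_4-2x_6)^2 .
\end{split}
\end{equation}
The six linear forms on the right are independent. Hence $q$ is a sum of three hyperbolic planes over $\Q$.

Let $W\le\mathrm O(q,\Z)$ be the group generated by the reflections
$$s_i(x):=x-(x,r_i)r_i .$$
We use the following consequence of the work of Vinberg \cite{Vi71} and of the characterization of Anosov reflection groups in \cite{DGKLM25}. The boundary map in the statement is that of a projective Anosov representation, see \cite{GW12}.

\begin{thm}[Danciger--Gu\'eritaud--Kassel--Lee--Marquis]\label{thm DGKLM}
Let $(m_{ij})$ be the Coxeter matrix of an infinite, irreducible, word hyperbolic Coxeter group $W_0$ of rank $k$. Consider a non-degenerate symmetric form on $\R^k$, with basis $r_1,\dots,r_k$, such that $(r_i,r_j)=-2\cos(\pi/m_{ij})$ if $m_{ij}<\infty$ and $(r_i,r_j)<-2$ if $m_{ij}=\infty$. Then the reflections in the $r_i$ define a faithful projective Anosov representation of $W_0$.

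In particular, there is a continuous equivariant map $\xi$ from the Gromov boundary $\partial W_0$ to the space of isotropic lines in $\R^k$. It sends distinct points to non-orthogonal lines, and it sends the attracting fixed point of an element of infinite order to its dominant eigenline.
\end{thm}

In our case $m_{12}=m_{34}=m_{56}=\infty$, $m_{23}=m_{45}=m_{61}=3$, and $m_{ij}=2$ for the remaining pairs $i\neq j$. This is the Coxeter matrix of a Lambert cube. The pairs of opposite faces are $\{1,2\}$, $\{3,4\}$ and $\{5,6\}$, three pairwise disjoint edges have dihedral angle $\pi/3$, and all the other dihedral angles are right. By Andreev's theorem \cite{An70}, this cube is a compact polyhedron in hyperbolic $3$-space. So Theorem \ref{thm DGKLM} applies. The group $W$ is isomorphic to the reflection group of this cube, and $\partial W$ is a $2$-sphere.

By \eqref{eq split} we may identify $(\Q^6,q)$ with $\wedge^2\Q^4$, equipped with the Pl\"ucker form. The action on $\wedge^2\Q^4$ is then an isogeny $\varphi\colon\SL(4)\to\SO(q)$, defined over $\Q$, with kernel $\{\pm I\}$. Isogenies take arithmetic groups to arithmetic groups \cite{Bo69}, so $\varphi(\SL(4,\Z))$ is commensurable with $\SO(q,\Z)$. Define
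$$\Delta:=\{g\in\SL(4,\Z)\mid\varphi(g)\in W\}.$$
Then $\varphi(\Delta)$ has finite index in $W$. So $\Delta$ is finitely presented, and it is virtually the fundamental group of a closed hyperbolic $3$-manifold. In particular $\Delta$ does not contain $\Z^2$, so it has infinite index in $\SL(4,\Z)$.

\begin{claim}\label{claim Zariski}
The group $\Delta$ is Zariski-dense in $\SL(4)$.
\end{claim}

\begin{proof}
This also follows from \cite{ADLM25}, but a direct proof is short. Let $\mathfrak h\subseteq\mathfrak{so}(q)\cong\wedge^2\R^6$ be the Lie algebra of the Zariski closure of $W$. It is $W$-invariant, and we have to show that it is everything. The element $s_1s_2$ has infinite order and fixes the orthogonal complement of the non-degenerate plane spanned by $r_1$ and $r_2$. So $r_1\wedge r_2\in\mathfrak h$. We use the formula
$$s_k(r_i\wedge r_j)-r_i\wedge r_j=r_k\wedge\bigl((r_j,r_k)r_i-(r_i,r_k)r_j\bigr).$$
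Suppose that $r_i\wedge r_{i+1}\in\mathfrak h$. Applying $s_{i+2}$ to it gives $r_i\wedge r_{i+2}\in\mathfrak h$. Applying $s_{i+3}$ and $s_{i+1}$ to the latter gives $r_i\wedge r_{i+3}\in\mathfrak h$ and $r_{i+1}\wedge r_{i+2}\in\mathfrak h$, respectively. By induction on $i$, the space $\mathfrak h$ contains every $r_i\wedge r_j$.
\end{proof}

An isotropic line in $\wedge^2\R^4$ is the Pl\"ucker point of a projective line in $\PP$. Two such projective lines are disjoint exactly when their Pl\"ucker points are not orthogonal. Let $\ell(z)\subseteq\PP$ be the projective line which corresponds to $\xi(z)$, for $z\in\partial W$.

\begin{claim}\label{claim fibration}
The lines $\ell(z)$, $z\in\partial W$, cover $\PP$.
\end{claim}

\begin{proof}
The set $E:=\{(z,x)\in\partial W\times\PP\mid x\in\ell(z)\}$ is a circle bundle over a $2$-sphere, so it is a closed topological $3$-manifold. The projection $E\to\PP$ is continuous, and it is injective because the lines are pairwise disjoint. Its image is compact, and it is open by invariance of domain. Hence the image is $\PP$.
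\end{proof}

\begin{claim}\label{claim rotation}
There is $g\in\Delta$ whose eigenvalues satisfy $|\nu_1|=|\nu_2|>|\nu_3|=|\nu_4|$, where $\nu_2=\bar\nu_1$ and $\nu_1/\nu_2$ is not a root of unity.
\end{claim}

\begin{proof}
The element $w:=s_1s_3s_2s_6$ preserves the span of $r_1,r_3,r_2,r_6$ and acts trivially on the quotient by this span. In this basis of the span,
$$s_1s_3=\begin{pmatrix}-I&B\\0&I\end{pmatrix},\qquad s_2s_6=\begin{pmatrix}I&0\\B&-I\end{pmatrix},\qquad B:=\begin{pmatrix}3&1\\1&0\end{pmatrix}.$$
Hence the characteristic polynomial of $w$ is
$$(x-1)^2\det\bigl((x+1)^2I-xB^2\bigr)=(x-1)^2(x^4-7x^3-15x^2-7x+1).$$
The roots of the quartic satisfy $x+x^{-1}=(7\pm3\sqrt{13})/2$. One of these two numbers is larger than $2$, and the other lies in $(-2,2)$. So the roots are $\mu^{\pm1}$ and $\zeta^{\pm1}$, with $\mu>1$ and $|\zeta|=1$. The number $\zeta+\zeta^{-1}$ has a Galois conjugate larger than $2$, so $\zeta$ is not a root of unity.

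Choose $N\ge1$ and $g\in\Delta$ with $\varphi(g)=w^N$, and order the eigenvalues $\nu_1,\dots,\nu_4$ of $g$ by decreasing absolute value. Their six pairwise products are $\mu^{\pm N},\zeta^{\pm N},1,1$. Thus $\nu_1\nu_2=\mu^N$ and $\nu_3\nu_4=\mu^{-N}$, and the other four products have absolute value one. This gives $|\nu_1|=|\nu_2|>|\nu_3|=|\nu_4|$.

Each of the pairs $\{\nu_1\nu_3,\nu_2\nu_4\}$ and $\{\nu_1\nu_4,\nu_2\nu_3\}$ has product one. So one of them is $\{1,1\}$ and the other is $\{\zeta^N,\zeta^{-N}\}$. Therefore
$$\frac{\nu_1}{\nu_2}=\frac{\nu_1\nu_3}{\nu_2\nu_3}=\zeta^{\pm N}.$$
This ratio is not real, and $\{\nu_1,\nu_2\}$ is invariant under complex conjugation. Hence $\nu_2=\bar\nu_1$.
\end{proof}

We can now finish the proof of Theorem \ref{thm minimal}. The element $g$ of Claim \ref{claim rotation} is complex. Let $\ell^+$ and $\ell^-$ be the $g$-invariant projective lines which correspond to $\{\nu_1,\nu_2\}$ and to $\{\nu_3,\nu_4\}$. The action of $g$ on $\ell^+$ is conjugate to an irrational rotation. The Pl\"ucker point of $\ell^+$ is the dominant eigenline of $\varphi(g)$, so $\ell^+=\ell(z_0)$ for some $z_0\in\partial W$.

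Let $X\subseteq\PP$ be a non-empty closed $\Delta$-invariant set. By Claim \ref{claim Zariski}, $\Delta$ acts irreducibly on $\R^4$, so there is a point $x\in X\setminus\ell^-$. The points $g^mx$ accumulate on $\ell^+$ as $m\to+\infty$. So $X$ meets $\ell^+$, and therefore contains it.

The set of $z\in\partial W$ with $\ell(z)\subseteq X$ is closed and invariant under $\varphi(\Delta)$, and it contains $z_0$. A finite index subgroup of $W$ acts minimally on $\partial W$, so this set is all of $\partial W$. By Claim \ref{claim fibration}, $X=\PP$.

\section{Questions}\label{sec questions}

\begin{que}
Is $\SL(n,\Z)$ invariably generated for $n\ge3$?

By Theorem \ref{thm real}, a positive answer would have to make use of complex elements. The assumption $D\neq\R$ cannot be dropped from Proposition \ref{prop tame}. If $g\in\SL(3,\Z)$ is complex, then after replacing $g$ by $g^{-1}$ if necessary, the limit points of $g^m/\|g^m\|$ as $m\to+\infty$ form a circle which is invariant under $T\mapsto-T$. Every real linear function vanishes somewhere on this circle, so $g$ is not tame. Moreover, Dey and Hurtado \cite{DH24} showed that a Zariski-dense subgroup of $\SL(3,\Z)$ which contains $g$ acts minimally on the full flag variety.
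\end{que}

\begin{que}
Are the groups $\SL(n,\Z[\sqrt2])$ and $\SL(n,\Z[1/p])$ invariably generated?

Our argument takes place over a single local field. In these groups an element of infinite order can be bounded at any one given place.
\end{que}

\begin{que}
For which $n$ does $\SL(n,\Z)$ have a finitely generated thin subgroup which acts minimally on $\PP^{n-1}(\R)$?

The group in Theorem \ref{thm minimal} depends on a fibration of $\PP^3(\R)$ by lines. It preserves a $2$-sphere in the Grassmannian of lines, so it does not act minimally on the full flag variety.
\end{que}

\end{document}
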